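\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\bI}{\mathbf I}
\newcommand{\bJ}{\mathbf J}
\newcommand{\uS}{\underline S}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Aut}{Aut}

\title{Eventual regularity and convergence of the Calabi flow}
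\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an $\ep$-regularity theorem for the weak Calabi flow in terms of the Mabuchi distance. It implies that on an extremal K\"ahler surface every weak Calabi flow becomes smooth after a finite time, and that the modified flow converges exponentially fast. The same holds on extremal toric manifolds of any dimension, for all smooth torus invariant initial data. On a general extremal manifold we show that convergence is equivalent to a growth condition on the potentials, which holds if the scalar curvature is bounded from below. In each dimension $n\geq3$ we construct weak flows which never become smooth. They show that the integrability threshold in our condition cannot be lowered.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M^n,\omega,J)$ be a compact connected K\"ahler manifold with $n\ge2$, and let
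\[
\cH=\{\vp\in C^\infty(M)\mid \omega_\vp=\omega+\ddb\vp>0\}.
\]
In order to find constant scalar curvature K\"ahler (cscK) metrics and extremal metrics, E. Calabi \cite{Cal} introduced the flow
\begin{equation}\label{CF}
\partial_t\vp=S(\vp)-\uS ,
\end{equation}
where $S(\vp)=\tr_{\omega_\vp}\Ric(\omega_\vp)$ and $\uS$ is its average. S.K. Donaldson \cite{Don04} gave a conjectural description of the solutions which exist for all time. In particular, if the class contains an extremal metric, then such a solution should converge to one, modulo the flow of the extremal vector field.

Let us make this precise. Suppose $\omega$ is extremal. Put $\zeta=S(0)-\uS$ and $Y=\mathrm{Re}\,\nabla^{1,0}\zeta$, and let $\sigma_t$ be the flow of $-Y$. If $\vp$ solves \eqref{CF}, then $\tilde\vp(t)=\sigma_t^*\vp(t)-\int_0^t\sigma_s^*\zeta\,ds$ solves the \emph{modified Calabi flow}
\begin{equation}\label{MCF}
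\partial_t\tilde\vp=S(\tilde\vp)-\uS-\zeta-Y\tilde\vp .
\end{equation}
The question is whether $\tilde\vp(t)$ converges.

Convergence from initial data near $\omega$ was studied by X.X. Chen and W.Y. He \cite{CH}, and by H.N. Huang and K. Zheng \cite{HZ}. H.Z. Li, B. Wang and K. Zheng \cite{LWZ} proved convergence on surfaces when the initial metric can be joined to $\omega$ by a path of metrics, each of which generates a global solution. In higher dimension they also assumed a uniform bound of $|S|$ along all these solutions. H.Z. Li, L.W. Zhang and K. Zheng \cite{LZZ}, building on the estimates of X.X. Chen and J.R. Cheng \cite{CC}, removed the path and needed only a uniform $L^p$ bound of $S$ with $p>n$, for initial data invariant under $JY$. On cscK surfaces, Li and Wang \cite{LW} showed that small Calabi energy implies global existence with a uniform Sobolev bound. Flows on surfaces with such a bound are studied in \cite{LWZ1,LWZ4}.

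Global existence itself can fail. A finite time singularity in the Fubini--Study class of $\mathbb{CP}^{10}$ is constructed in \cite{OAI}. It is therefore natural to pose Donaldson's question for the \emph{weak Calabi flow} of J. Streets \cite{St1,St2}. This flow exists for all time on the completion $\cE^2$ of $\cH$, and it agrees with the smooth flow as long as the latter exists. R. Berman, T. Darvas and C.H. Lu \cite{BDL} proved that in a cscK class it converges in the $L^1$ Mabuchi distance, and they asked whether it is smooth for $t>0$. Smoothing is known for initial metrics which are $L^\infty$-close to a smooth one \cite{HeZ}, and for invariant data on an abelian surface \cite{Hu}.

We say that a weak Calabi flow $\vp(t)$ on an extremal manifold \emph{converges smoothly} if it is a smooth solution of \eqref{CF} for all large $t$, and $\tilde\vp(t)$ converges exponentially fast in every $C^k$ to a potential of $\varrho^*\omega$, for some $\varrho\in\Aut_0(M,J)$.

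\begin{theorem}\label{T1}
Suppose $(M^2,\omega,J)$ is an extremal K\"ahler surface. Then the weak Calabi flow starting from any $\vp_0\in\cE^2$ converges smoothly.
\end{theorem}

This removes both the path and the global existence assumption from \cite[Theorem 1.2]{LWZ}. No condition on energy, curvature or symmetry takes their place. For higher dimension we use the $L^p$ Mabuchi distance $d_p$ and the corresponding completion $\cE^p$.

\begin{definition}\label{mod}
For $n\geq3$, a weak Calabi flow has \emph{moderate growth} if, for all large $t$,
\[
\vp(t)\in\cE^p,\quad d_p(0,\vp(t))\le Ct^\gamma,\qquad\text{where }\ p>n,\quad 1\le\gamma<\frac{n(p-2)}{p(n-2)} .
\]
For $n=2$, every weak Calabi flow is said to have moderate growth.
\end{definition}

The value $\gamma=1$ is allowed for every $p>n$. For comparison, every weak flow satisfies $d_2(0,\vp(t))=O(t)$.

\begin{theorem}\label{T2}
Suppose $(M^n,\omega,J)$ is an extremal K\"ahler manifold. A weak Calabi flow converges smoothly if and only if it has moderate growth.
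\end{theorem}

\begin{corollary}\label{C1}
Suppose $(M^n,\omega,J)$ is extremal and $n\ge3$. A global smooth solution of \eqref{CF} converges smoothly if $S\ge-C(1+t)^\beta$ for some $0\le\beta<\frac2{n-2}$, or if $S$ is bounded in $L^p(\omega_{\vp(t)}^n)$ for some $p>n$.
\end{corollary}

The first case improves \cite[Theorem 1.4]{LWZ}. The second, together with the extension theorem of \cite{LZZ}, removes the invariance assumption from the convergence theorem of that paper. On toric manifolds we prove the growth condition a priori.

\begin{theorem}\label{T3}
Suppose $(M^n,\omega,J)$ is an extremal toric K\"ahler manifold. Then the weak Calabi flow starting from any torus invariant $\vp_0\in\cE^p$ with $p>n$ converges smoothly. In particular, this holds for every smooth torus invariant $\vp_0$.
\end{theorem}

The example of \cite{OAI} is $U(10)$-invariant. Hence its weak continuation becomes smooth again and converges to a Fubini--Study metric. The threshold $n$ for $p$ cannot be lowered, either in Definition \ref{mod} or in Theorem \ref{T3}.

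\begin{theorem}\label{T4}
On every toric K\"ahler manifold of dimension $n\ge3$ there is a torus invariant weak Calabi flow such that $\vp(t)\in\cE^p$ and $d_p(0,\vp(t))\le C_p(1+t)$ for all $p<n$ and $t\ge0$, while $\vp(t)\notin\cE^n$ for every $t\geq0$.
\end{theorem}

Our method also applies when the complex structure jumps in the limit. Following X.X. Chen and S. Sun \cite{CS}, a K\"ahler structure $(\omega',J')$ on $M$ is \emph{adjacent} to $\cH$ if it is a smooth limit of pull-backs of structures $(\omega_{\psi_i},J)$, $\psi_i\in\cH$, by diffeomorphisms.

\begin{theorem}\label{T5}
Suppose $[\omega]$ is integral and a cscK structure $(\omega',J')$ is adjacent to $\cH$. Then every weak Calabi flow of moderate growth is smooth for large $t$, and $(M,\omega_{\vp(t)},J)$ converges to $(M,\omega',J')$ in the smooth Cheeger--Gromov topology. In particular, this holds for all weak flows when $n=2$.
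\end{theorem}

This covers the degenerations considered in \cite[Theorems 1.3 and 1.5]{LWZ}. We do not prove that moderate growth is automatic for smooth initial data without symmetry when $n\ge3$. That case of Donaldson's conjecture remains open here.

The main new tool is Theorem \ref{epsreg}. Suppose a weak flow is at distance $\ep$ from a smooth flow. The decrease of the distance controls their relative entropy. As a result, within a time $\ep^\kappa$ one can restart the smooth flow from a slightly corrected potential, so that the distance is halved. Both the waiting times and the corrections are summable, so the smooth flows reach the weak flow in finite time. The scheme is in the spirit of improvement of flatness (compare \cite{Sav}) and of Nash--Moser smoothing. The second new tool is an exponential integral estimate on the moment polytope, Lemma \ref{toricG}.

The paper is organized as follows. Section 2 proves the $\ep$-regularity theorem. Section 3 proves Theorems \ref{T1}, \ref{T2} and \ref{T5}. Section 4 treats toric manifolds and proves Theorems \ref{T3} and \ref{T4}.

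\section{Regularity from the Mabuchi distance}

\subsection{Preliminaries}

Put $V=\int_M\omega^n$ and $\mu_\vp=V^{-1}\omega_\vp^n$. The distance $d_p$ is induced by the norms of $L^p(\mu_\vp)$, and we write $d=d_2$. By Darvas \cite{Dar}, the completion of $(\cH,d_p)$ is the finite energy class $\cE^p$, decreasing sequences with limit in $\cE^p$ converge in $d_p$, and
\begin{equation}\label{darvas}
C^{-1}d_p(\vp,\psi)^p\le\int_M|\vp-\psi|^p\,(d\mu_\vp+d\mu_\psi)\le C\,d_p(\vp,\psi)^p,\qquad C=C(n,p).
\end{equation}
Hence the distances $d_p$ satisfy H\"older's interpolation inequalities up to constants. In particular,
\begin{equation}\label{interp}
d_n\le C\,d^{\,\theta}d_p^{1-\theta},\qquad \theta=\theta(p)=\frac{2(p-n)}{n(p-2)}\quad(p>n\ge3).
\end{equation}
For $n=2$ we always take $p=2$ and $\theta=1$.

The K-energy $\cK$ has gradient $\uS-S$. It extends to a convex lower semicontinuous function on the CAT(0) space $\cE^2$. For $\lambda>0$, let $W_\lambda\vp$ be the unique minimizer of $\cK+d(\cdot,\vp)^2/2\lambda$. The weak Calabi flow is $\vp(t)=\lim_{j\to\infty}W_{t/j}^j\vp(0)$. We use the following facts from \cite{St1,St2,BDL}. The weak flow is a continuous semigroup, it does not increase $d$, and it agrees with smooth solutions of \eqref{CF}. Moreover $\cK(\vp(t))<\infty$ for $t>0$, and
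\begin{equation}\label{EVI}
\tfrac12d(\vp(b),\chi)^2-\tfrac12d(\vp(a),\chi)^2\le\int_a^b\big(\cK(\chi)-\cK(\vp(t))\big)\,dt,\qquad\chi\in\cE^2 .
\end{equation}
Since $d(\vp(t+1),\vp(t))$ is nonincreasing, $d(0,\vp(t))\le C(1+t)$.

\begin{definition}
A potential $\psi\in\cH$ is \emph{$\Lambda$-bounded} if there are at most $\Lambda$ holomorphic charts onto $B_3\subset\mathbb C^n$, whose unit balls cover $M$, in which $g_\psi\ge\Lambda^{-1}$ and $\|g_\psi\|_{C^2}\le\Lambda$. A smooth Calabi flow is \emph{$\Lambda$-regular} on a time interval if one such atlas works for all these times, with $C^8$ in place of $C^2$.
\end{definition}

H\"older norms of functions are taken on the balls $B_2$ of such an atlas. By the Cauchy estimates, two such atlases give uniformly equivalent norms.

Let $\psi$ be $\Lambda$-bounded and $\vp\in\cE^2$. We use the notation
\[
u=\vp-\psi,\quad u_\pm=\max(\pm u,0),\quad \mu=\mu_\psi,\quad\nu=\mu_\vp,\quad D=d(\vp,\psi),\quad m=\|u\|,
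\]
where $\|\cdot\|$ is the norm of $L^2(\mu)$. If $\nu=f\mu$, the relative entropy is $H=\int f\log f\,d\mu$. Otherwise $H=\infty$. We also set
\[
E=\frac1{(n+1)V}\sum_{j=0}^n\int u\,\omega_\vp^j\wedge\omega_\psi^{n-j},\qquad \bJ=\int u\,d\mu-E,
\]
\[
\bI=\int u\,(d\mu-d\nu)=\frac1V\sum_{j=0}^{n-1}\int\sqrt{-1}\partial u\wedge\bar\partial u\wedge\omega_\vp^j\wedge\omega_\psi^{n-1-j}.
\]
These three functionals are $d$-continuous, and
\begin{equation}\label{IJ}
0\le\bJ\le\tfrac n{n+1}\bI,\qquad \|\nabla u\|^2\le C\bI,\qquad \bI\le Cd_1(\vp,\psi)\le CD .
\end{equation}
Unless stated otherwise, constants depend only on $n$, $V$ and $\Lambda$. The Chen--Tian formula, which holds on $\cE^2$ by \cite{BDL}, reads
\[
\cK(\vp)-\cK(\psi)=H+\uS E-\frac1V\sum_{j=0}^{n-1}\int u\,\Ric(\omega_\psi)\wedge\omega_\vp^j\wedge\omega_\psi^{n-1-j}.
\]
In the last two terms, replace the factors $\omega_\vp$ by $\omega_\psi$ one at a time. After an integration by parts, each error is bounded by $C\bI$. Therefore
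\begin{equation}\label{CT}
\cK(\vp)-\cK(\psi)+\int u\,(S(\psi)-\uS)\,d\mu\ \ge\ H-C\bI .
\end{equation}

We record three standard consequences of $\Lambda$-boundedness. The sub-mean value inequality gives $\sup u\le C(s^{-n}m+s^2)$ for $0<s\le1$. Hence
\begin{equation}\label{sup}
-m\le\sup u\le C\big(m+m^{\frac2{n+2}}\big).
\end{equation}
The H\"ormander--Tian estimate \cite{Tian} gives a uniform $\alpha_0>0$ such that
\begin{equation}\label{skoda}
\int e^{-\alpha_0(w-\sup w)}d\mu\le C\quad\text{for all $\omega_\psi$-plurisubharmonic } w .
\end{equation}
Finally, convolution in the charts and a partition of unity give positivity preserving smoothing operators $R_\rho$, $0<\rho<1$, with
\begin{equation}\label{moll}
\|R_\rho w-w\|\le C\rho\|\nabla w\|,\qquad\|R_\rho w\|_{C^5}\le C\rho^{-n-5}\|w\| .
\end{equation}

\subsection{Estimates based on entropy bound}

Suppose $H<\infty$. Since $H=\int(f\log f-f+1)\,d\mu$, pointwise comparison gives
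\begin{equation}\label{ent}
\int_{\{f\le2\}}(f-1)^2d\mu+\int_{\{f>2\}}(1+\log f)\,d\nu\le CH,\qquad\int(1-\sqrt f)^2d\mu\le H .
\end{equation}
Writing $1-f=(1+\sqrt f)(1-\sqrt f)$ and using \eqref{darvas}, we obtain
\begin{equation}\label{IH}
\bI\le CD\sqrt H .
\end{equation}

To control $u$ on $\{f>2\}$ we need a Moser--Trudinger inequality of the type proved by Di Nezza, Guedj and Lu \cite{DGL}. The dependence of the constants on the distance matters here, so we give a proof. It uses the auxiliary equation method of Guo, Phong and Tong \cite{GPT}.

\begin{lemma}\label{MT}
Let $\vp,\psi\in\cH$, $q\ge1$, and let $\sigma>0$ satisfy $\sigma\ge\|u_-\|_{L^q(\nu)}$. There is a function $w$ with $\psi+w\in\cH$ and $\sup w=0$ such that
\[
u_-^{1+q/n}\le C_1\sigma^{q/n}(\sigma-w),\qquad C_1=C_1(n,q)\ge1 .
\]
\end{lemma}

\begin{proof}
Choose a smooth positive $h\ge u_-^q$ with $\int h\,d\nu=2\sigma^q$. By Yau's theorem \cite{Yau}, we can solve $\mu_{\psi+w}=h\nu/(2\sigma^q)$ with $\sup w=0$. Define constants by
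\[
b=\frac n{n+q},\qquad a^{n+q}=2\sigma^qb^{-n},\qquad L^{1-b}=ab .
\]
Then $a$ and $L$ are fixed multiples of $\sigma^{1-b}$ and $\sigma$. Consider a maximum point of $-u-a(L-w)^b$. There $\ddb u\ge\kappa\ddb w$, where $\kappa=ab(L-w)^{b-1}\le1$. Thus $\omega_\vp\ge\kappa\,\omega_{\psi+w}$ at this point, and taking determinants gives
\[
u_-^q\le h\le2\sigma^q\kappa^{-n}=a^q(L-w)^{qb}.
\]
So the maximum is nonpositive, which proves the lemma.
\end{proof}

\begin{lemma}\label{tail}
Let $q\in\{1,n\}$ and $\vp\in\cE^2\cap\cE^q$. Suppose $\psi$ is $\Lambda$-bounded, $D\le R$ and $H<\infty$. Then for $0<\eta\le\frac12$,
\[
\int_{\{f>2\}}u_-^{1+q/n}\,d\nu\le C\,d_q(\vp,\psi)^{q/n}\Big(H\log\frac1\eta+\eta\Big),
\]
where $C$ also depends on $R$.
\end{lemma}

\begin{proof}
We may assume $\vp\neq\psi$. Let $\sigma=Cd_q(\vp,\psi)$ with $C$ as in \eqref{darvas}, and put $X=\sigma^{-q/n}u_-^{1+q/n}$. Suppose first that $\vp$ is smooth. Where $u_-\le2C_1\sigma$ we have $X\le Cu_-$. Elsewhere Lemma \ref{MT} gives $X\le-2C_1w$. By \eqref{sup} and \eqref{skoda}, there is a uniform $c>0$ with
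\[
\int e^{cX}d\mu\le C .
\]
By approximation and Fatou's lemma, this holds for general $\vp$. Now integrate Young's inequality $cXf\le f\log(f/\eta)+\eta e^{cX}$ over $\{f>2\}$ and use \eqref{ent}.
\end{proof}

\subsection{From distance to entropy bound}

The next lemma is a one-sided form of Chen's first variation formula \cite{Chen}. It involves no geodesic, so it passes to $\cE^2$.

\begin{lemma}\label{var}
Let $\vp\in\cE^2$, and let $\psi_s$, $a\le s\le b$, be a smooth path in $\cH$ with velocity $\psi'_s$. Then
\[
\tfrac12d(\vp,\psi_b)^2-\tfrac12d(\vp,\psi_a)^2\le\int_a^b\Big(-\int_M(\vp-\psi_s)\psi_s'\,d\mu_{\psi_s}+\big(\max_M\psi_s'\big)\,\bJ(\vp,\psi_s)\Big)ds .
\]
\end{lemma}

\begin{proof}
By continuity we may assume $\vp\in\cH$. Let $\Gamma(\tau)$, $0\le\tau\le1$, be the $\ep$-geodesic from $\psi_s$ to $\vp$. It solves $(\ddot\Gamma-|\partial\dot\Gamma|^2_\Gamma)\mu_\Gamma=\ep\mu_0$ and depends smoothly on $s$. This is the Euler--Lagrange equation of
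\[
A_\ep(s)=\int_0^1\Big(\frac12\int\dot\Gamma^2d\mu_\Gamma+\ep\int\Gamma\,d\mu_0\Big)d\tau .
\]
Hence $A_\ep'(s)=-\int\dot\Gamma(0)\psi_s'\,d\mu_{\psi_s}$. By \cite{Chen}, $A_\ep(s)\to\frac12d(\vp,\psi_s)^2$ as $\ep\to0$.

Put $u=\vp-\psi_s$. Since $\ddot\Gamma\ge0$, we have $u-\dot\Gamma(0)\ge0$. The second derivative of $E$ along $\Gamma$ equals $\ep$, so $\int(u-\dot\Gamma(0))\,d\mu_{\psi_s}=\bJ+\ep/2$. It follows that
\[
A_\ep'(s)\le-\int u\,\psi_s'\,d\mu_{\psi_s}+(\max\psi_s')(\bJ+\ep/2).
\]
Integrate in $s$ and let $\ep\to0$.
\end{proof}

We deduce a quantitative version of the contraction property of Calabi and Chen \cite{CaCh}.

\begin{proposition}\label{diss}
Suppose $\vp(t)$ is a weak Calabi flow and $\psi(t)$ is a smooth Calabi flow which is $\Lambda$-bounded for each $t\in[a,b]$. There is a uniform constant $C_0$ such that the quantities attached to $(\vp(t),\psi(t))$ satisfy
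\[
\int_a^b(H-C_0\bI)\,dt\le\tfrac12D(a)^2-\tfrac12D(b)^2 .
\]
\end{proposition}

\begin{proof}
Partition $[a,b]$. On each subinterval, first move $\vp$ and use \eqref{EVI}, then move $\psi$ and use Lemma \ref{var}. As the mesh tends to zero, we obtain
\[
\tfrac12D(b)^2-\tfrac12D(a)^2\le\int_a^b\Big(\cK(\psi)-\cK(\vp)-\int u\,(S(\psi)-\uS)\,d\mu+C\bJ\Big)dt .
\]
Now apply \eqref{CT} and \eqref{IJ}.
\end{proof}

\subsection{Forward regularity improvement}

\begin{theorem}\label{epsreg}
Let $q=2$ if $n=2$, and let $q>n$ if $n\ge3$. There are constants $\ep_0>0$ and $C$, depending on $n,V,\Lambda,q$, with the following property.

Suppose $\psi(t)$ is a $\Lambda$-regular Calabi flow on $[0,1]$, and $\vp(t)$ is a weak Calabi flow with
\[
d(\vp(0),\psi(0))\le\ep\le\ep_0,\qquad\sup_{0\le t\le1}d_q(\vp(t),\psi(t))\le1 .
\]
Then $\vp$ is a smooth Calabi flow on $[\frac12,1]$, and $\|\vp(t)-\psi(t)\|_{C^{4,1/2}}\le C\sqrt\ep$ there.
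\end{theorem}

For $n=2$ the second hypothesis follows from the first.

\begin{proof}
We work in the atlas of $\psi$. The linearization of \eqref{CF} along $\psi$ is $\partial_t+\Delta^2+R^{i\bar j}\partial_i\partial_{\bar j}$. By the parabolic Schauder theory and the inverse function theorem, there is a uniform $r_1>0$ such that the following holds.
\begin{itemize}
\item[$(*)$] For $t_0\in[0,\frac12]$, every smooth potential within $r_1$ of $\psi(t_0)$ in $C^{4,1/2}$ generates a smooth Calabi flow on $[t_0,1]$, which is $2\Lambda$-bounded in the same atlas. The solution, measured in the parabolic $C^{4,1/2}$ norm, is a uniformly Lipschitz function of the initial value.
\end{itemize}
Put $\ep_k=2^{-k}\ep$ and $2\kappa=\min\{\theta(q),\frac1{n+5}\}$. Starting from $t_0=0$ and $\psi_0=\psi$, we construct times $t_k$ and smooth flows $\psi_k$ on $[t_k,1]$ such that
\begin{equation}\label{ind}
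d(\vp(t_k),\psi_k(t_k))\le\ep_k,\qquad 0\le t_{k+1}-t_k\le\ep_k^\kappa,\qquad\|\psi_{k+1}-\psi_k\|_{C^{4,1/2}(M\times[t_{k+1},1])}\le C\sqrt{\ep_k}.
\end{equation}
All constants below are independent of $k$.

Suppose $\psi_k$ has been constructed. If $\ep_0$ is small, summing the earlier steps shows that $t_k+\ep_k^\kappa\le\frac14$, that $\psi_k$ is within $r_1/2$ of $\psi$, and that $d_q(\vp(t),\psi_k(t))\le2$. Consider the pair $(\vp(t),\psi_k(t))$ for $t\geq t_k$. We have $D\le\ep_k$, so \eqref{IH} gives $C_0\bI\le\frac12H+C\ep_k^2$. By Proposition \ref{diss}, there is a time $t_{k+1}\in[t_k,t_k+\ep_k^\kappa]$ at which
\begin{equation}\label{goodtime}
H+\bI\le C\ep_k^{2-\kappa}.
\end{equation}
At this time, let $\rho=\ep_k^{1/(2n+10)}$ and $w=R_\rho u$. Since $m\le C\ep_k$, \eqref{moll} gives $\|w\|_{C^5}\le C\sqrt{\ep_k}$. Let $\psi_{k+1}$ be the flow starting from $\psi_k(t_{k+1})+w$. The last inequality of \eqref{ind} follows from $(*)$.

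It remains to estimate the new distance. By \eqref{darvas}, at time $t_{k+1}$,
\[
d(\vp,\psi_{k+1})^2\le C\|u-w\|^2+C\int_{\{f>2\}}(w^2+u_+^2+u_-^2)\,d\nu .
\]
We bound the first term by \eqref{moll} and \eqref{IJ}. We bound the terms $w^2$ and $u_+^2$ by \eqref{sup} and \eqref{ent}. For $u_-^2$ we use Lemma \ref{tail} with exponent $n$ and $\eta=\ep_k^2$, noting that $d_n\le C\ep_k^{\theta(q)}$ by \eqref{interp}. With \eqref{goodtime}, this gives
\[
d(\vp,\psi_{k+1})^2\le C\rho^2\bI+C\Big(\ep_k+\ep_k^{\frac4{n+2}}\Big)H+C\ep_k^{\theta(q)}\Big(H\log\frac1{\ep_k}+\ep_k^2\Big)\le C\ep_k^{2+\kappa}\log\frac1{\ep_k}.
\]
The right side is at most $\ep_{k+1}^2$ if $\ep_0$ is small. The induction is complete.

By \eqref{ind}, the flows $\psi_k$ converge on $M\times[\frac14,1]$ to a classical solution of \eqref{CF} within $C\sqrt\ep$ of $\psi$. It is smooth for $t>\frac14$ by parabolic regularity. It equals $\vp$, because $d(\vp(t),\psi_k(t))\le\ep_k$ for $t\ge\frac14$.
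\end{proof}

\section{Asymptotic behavior of the Calabi flow}

\subsection{Trapping sets}

\begin{definition}\label{trap}
A nonempty set $\cN\subset\cH$ is \emph{trapping} if there are $\Lambda,r,T_0>0$ such that every Calabi flow $\psi(t)$ starting in $\cN$ exists smoothly for all time and, for each $t\ge T_0$,
\begin{itemize}
\item $\psi$ is $\Lambda$-regular on $[t,t+1]$;
\item $\psi(t)+w\in\cN$ for all smooth $w$ with $\|w\|_{C^{4,1/2}}\le r$.
\end{itemize}
\end{definition}

\begin{theorem}\label{attract}
If $\cN$ is trapping, then every weak Calabi flow of moderate growth enters $\cN$ in finite time.
\end{theorem}

We first study potentials $\psi$ which almost minimize the distance to $\vp$ among their smooth perturbations. The distance itself need not be small.

\begin{lemma}\label{key}
Given $\Lambda,R,r>0$, there are $e_0\in(0,\frac12)$ and $C$ with the following property.

Suppose $\vp\in\cE^n$, $\psi$ is $\Lambda$-bounded, $D\le R$ and $0<e\le e_0$. Suppose that
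\begin{enumerate}
\item[(1)] $H\le C_0\bI+e$;
\item[(2)] $d(\vp,\psi+w)^2\ge D^2-e$ whenever $\psi+w\in\cH$ and $\|w\|_{C^{4,1/2}}\le r$.
\end{enumerate}
Then $D^2\le Ce\big(1+d_n(\vp,\psi)\log\frac1e\big)$.
\end{lemma}

\begin{proof}
Assume $\vp\ne\psi$. The quantities $m,\bI,H$ and $\sup u$ are uniformly bounded. We write $o(1)$ for quantities which tend to zero uniformly as $e\to0$.

For $w$ small in $C^5$, apply Lemma \ref{var} to $\psi+sw$, $0\le s\le1$. Along this path, $\bJ$ and the density of $\mu_{\psi+sw}$ change by $O(\|w\|_{C^5})$. So (2) gives
\[
\int uw\,d\mu-(\max w)\bJ\le\tfrac12e+C\|w\|_{C^5}^2 .
\]
Rescaling an arbitrary smooth $w$ to have norm $\sqrt e$, we obtain
\begin{equation}\label{test}
\int uw\,d\mu\le(\max w)\,\bJ+C\sqrt e\,\|w\|_{C^5}\qquad\text{for all }w\in C^\infty(M).
\end{equation}

\emph{Step 1. The distance $a=d_1(\vp,\psi)$ is $o(1)$.}
Take $w=-R_\rho u_-\le0$ in \eqref{test}. By \eqref{moll} and \eqref{IJ},
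\[
\|u_-\|^2\le C\rho+C\rho^{-n-5}\sqrt e .
\]
Hence $\|u_-\|=o(1)$. By \eqref{ent}, $\nu(A)\le N\mu(A)+C/\log N$ for all Borel sets $A$ and $N>2$. Thus $\nu(u_->\delta)=o(1)$ for each fixed $\delta>0$. By Lemma \ref{tail} with $q=1$, the integral $\int u_-^{1+1/n}d\nu$ is bounded. Therefore $\int u_-\,d\nu=o(1)$.

Next, $w=1$ in \eqref{test} gives $E\le C\sqrt e$. By \eqref{IJ}, $\int u\,d\mu+n\int u\,d\nu\le(n+1)E$. It follows that $\int u_+(d\mu+d\nu)=o(1)$. Now \eqref{darvas} gives $a=o(1)$, and so $\bI=o(1)$.

\emph{Step 2. We have $H+\bI\le C(m^2+e)$.}
By \eqref{ent},
\[
\bI=\int u(1-f)\,d\mu\le Cm\sqrt H+\int_{\{f>2\}}u_-\,d\nu .
\]
Use $u_-\le a^{1/2}+a^{-1/(2n)}u_-^{1+1/n}$, and apply Lemma \ref{tail} with $q=1$ and $\eta=a^2$. This bounds the last integral by $o(1)(H+a^2)$. Moreover,
\[
\int|u|\,d\nu=2\int u_+d\nu+\bI-\int u\,d\mu\le C(m+H+\bI),
\]
so $a^2\le C(m^2+H+\bI)$. Therefore $\bI\le Cm\sqrt H+o(1)(m^2+H+\bI)$. Together with (1), this proves the claim for small $e_0$.

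\emph{Step 3.} Take $w=R_\rho u$ in \eqref{test}. By \eqref{moll} and \eqref{IJ},
\[
m^2\le C\rho\,m\sqrt{\bI}+C\rho^{-n-5}m(\bI+\sqrt e).
\]
Hence $m^2\le(C\rho^2+C_\rho\bI)\bI+C_\rho e$. Fix $\rho$ small, and then take $e_0$ small. Steps 1 and 2 give $m^2+H\le Ce$. Finally, \eqref{darvas} and \eqref{ent} give
\[
D^2\le Cm^2+CH+C\int_{\{f>2\}}u_-^2\,d\nu ,
\]
and we conclude by Lemma \ref{tail} with $q=n$ and $\eta=e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{attract}]
Let $p,\gamma$ be as in Definition \ref{mod}, with $p=2$ and $\gamma=1$ if $n=2$. Put $\theta=\theta(p)$. The condition on $\gamma$ says that $\gamma(1-\theta)<1$. Fix $\beta\in(\gamma(1-\theta),1)$. In this proof, constants may depend on the flow and on $\cN$.

Let $\delta(t)$ be the $d$-distance from $\vp(t)$ to $\cN$. By contraction and Definition \ref{trap}, $\delta(t')\le\delta(t)$ whenever $t'\ge t+T_0$. Put $t_k=k(2T_0+1)$ and $\delta_k=\delta(t_k)$. We claim that for large $k$,
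\begin{equation}\label{rec}
\delta_{k+1}^2\le Ck^\beta(\delta_k^2-\delta_{k+1}^2).
\end{equation}

Let $0<\xi<1$. Choose a flow $\psi(t)$, $t\ge t_k$, with $\psi(t_k)\in\cN$ and $d(\vp(t_k),\psi(t_k))^2\le\delta_k^2+\xi$. Put $e=\delta_k^2-\delta_{k+1}^2+\xi$ and $R^2=\delta_0^2+1$. For $s\in[t_k+T_0,t_k+T_0+1]$ and smooth $w$ with $\|w\|_{C^{4,1/2}}\le r$, we have
\[
D(s)^2\le\delta_k^2+\xi\le R^2,\qquad d(\vp(s),\psi(s)+w)\ge\delta(s)\ge\delta_{k+1}.
\]
Thus condition (2) of Lemma \ref{key} holds throughout this interval. By Proposition \ref{diss}, condition (1) holds at some time $s$ of the interval. Fix this $s$.

Applying \eqref{sup} to the pairs $(0,\psi(s))$ and $(\psi(s),0)$, we get $\|\psi(s)\|_{L^\infty}\le C(1+d(0,\psi(s)))\le Ck$. Hence
\begin{equation}\label{poly}
d_p(\vp(s),\psi(s))\le Ck^\gamma .
\end{equation}
If $e\ge\min\{e_0,D^2\}$, then $D^2\le Ce$. Otherwise, Lemma \ref{key} and \eqref{interp} give
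\[
\frac{D^2}e\le C+Ck^{\gamma(1-\theta)}D^\theta\log\frac1e\le Ck^{\gamma(1-\theta)}\Big(1+\log\frac{D^2}e\Big),
\]
since $D^\theta|\log D|$ is bounded. In both cases $\delta_{k+1}^2\le D^2\le Ck^\beta e$. Letting $\xi\to0$ proves \eqref{rec}.

It follows from \eqref{rec} that $\delta_k< C\exp(-ck^{1-\beta})$ for some $c>0$. Choose $\psi(t_k)\in\cN$ within this distance of $\vp(t_k)$. The bound \eqref{poly} holds on the whole interval $[t_k+T_0,t_k+T_0+1]$. If $n\ge3$, fix $q\in(n,p)$. By interpolation, $d_q(\vp,\psi)$ tends to zero uniformly on this interval as $k\to\infty$. So Theorem \ref{epsreg} applies for large $k$. At the end of the interval, $\vp$ is smooth and within $r$ of $\psi$ in $C^{4,1/2}$. Hence it lies in $\cN$.
\end{proof}

\subsection{Convergence of K\"ahler potentials}

In this subsection $\omega$ is extremal. Let $\cG$ be the group of maps $\vp\mapsto\varrho^*\vp+h$, where $\varrho\in\Aut_0(M,J)$ preserves $Y$ and $\varrho^*\omega=\omega_h$. The functions $\varrho^*\zeta$ and $\zeta+Yh$ agree, since they have the same $\ddb$ and both have $\mu_h$-average zero. Hence $\cG$ commutes with both \eqref{CF} and \eqref{MCF}. These two flows differ by elements of $\cG$.

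We need a uniform version of the local stability theorems in \cite{CH,HZ,LWZ}. It follows from the usual argument for a normally stable family of equilibria.

\begin{proposition}\label{local}
For small $r_0>0$, the set $\cN=\cG\cdot\{v\in\cH\mid\|v\|_{C^{4,1/2}}<r_0\}$ is trapping, and every Calabi flow starting in $\cN$ converges smoothly.
\end{proposition}

\begin{proof}
Let $\cD=\bar\partial\nabla^{1,0}$. On real functions, the linearization of $S$ at $0$ is $-\mathrm{Re}\,\cD^*\cD+Y$. So the linearization of \eqref{MCF} at the fixed point $0$ is $\partial_tv=-Lv$, where $L=\mathrm{Re}\,\cD^*\cD$. This operator is elliptic and self-adjoint, with $\int vLv\,d\mu_0=\int|\cD v|^2d\mu_0$.

For $k\in\ker L$, the field $Y_k=\mathrm{Re}\,\nabla^{1,0}k$ is holomorphic and $JY_k$ is Killing. Thus $JY_k$ preserves $\zeta$ and $Y$, and so $[Y_k,Y]=0$. Let $g_k\in\cG$ be given by $\varrho=\exp Y_k$ and $h=\int_0^1(\exp sY_k)^*k\,ds$. Then $g_k(0)=k+O(|k|^2)$.

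Write $|\cdot|$ for the $C^{4,1/2}$ norm, and $k(v)$ for the $L^2$ projection of $v$ to $\ker L$. Fix $T$ such that $|e^{-TL}v-k(v)|\le\frac18|v|$ for all $v$. As in $(*)$, the time-$T$ map $\Phi$ of \eqref{MCF} is defined near $0$, and $\Phi(v)=e^{-TL}v+O(|v|^2)$. For small $r_0$ it follows that
\[
\big|g_{k(v)}^{-1}\Phi(v)\big|\le\tfrac12|v|\qquad\text{whenever }|v|<r_0 .
\]
Put $v_0=v$ and $v_{j+1}=g_{k(v_j)}^{-1}\Phi(v_j)$. Then $|v_j|\le2^{-j}r_0$ and $\Phi^j(v)=g_{k(v_0)}\cdots g_{k(v_{j-1})}v_j$. The products converge geometrically in $\cG$. By parabolic smoothing, the modified flow converges exponentially fast in every $C^l$ to a point of $\cG\cdot0$, with constants independent of $v$. Both assertions follow, using pull-backs of a fixed atlas in Definition \ref{trap}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
A flow of moderate growth converges smoothly by Theorem \ref{attract} and Proposition \ref{local}. Conversely, if a flow converges smoothly, then $S$ is bounded for large $t$. So $\|\vp(t)\|_{L^\infty}=O(t)$, and the flow has moderate growth.
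\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
In the first case $\vp(t)\ge-C(1+t)^{1+\beta}$, while $\sup\vp(t)\le C(1+t)$ by \eqref{sup}. Since $1+\beta<\frac n{n-2}$, Definition \ref{mod} holds with $\gamma=1+\beta$ and $p$ large. In the second case the flow has bounded $d_p$-speed, so it holds with $\gamma=1$.
\end{proof}

\subsection{Convergence of complex structures}

Let $Ca=\int(S-\uS)^2d\mu$ be the Calabi energy. We use two results of Chen and Sun \cite{CS}.
\begin{itemize}
\item If $[\omega]$ is integral, any two cscK structures adjacent to $\cH$ are isomorphic.
\item If $(\omega',J')$ is cscK, there are $c>0$ and $b\in[1,2)$ such that $\int|\cD S|^2d\mu\ge c\,Ca^{b}$ for all integrable $\omega'$-compatible complex structures close to $J'$ in $C^k$, with $k$ large.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{T5}]
Fix a large $k$. Let $\cU_s$ be the set of $\psi\in\cH$ such that some pull-back of $(\omega_\psi,J)$ is at $C^k$ distance less than $s$ from $(\omega',J')$. Fix a small $s$. By integrality, the pulled back form lies in $[\omega']$. By Moser's argument, the inequality $\int|\cD S|^2d\mu\ge c\,Ca^b$ then holds on $\cU_s$. By the short time theory near the stationary solution $(\omega',J')$ (see \cite{CH,CS}), flows starting in $\cU_s$ exist on $[0,2]$. On $[1,2]$ they have uniformly bounded geometry of all orders.

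Given $s'>0$ and any order of differentiability, there is $\eta>0$ such that a time slice $\psi(t)$, $t\in[1,2]$, of such a flow is $s'$-close to $(\omega',J')$ up to diffeomorphism, provided $Ca(\psi(t))<\eta$. Otherwise, compactness would give an adjacent cscK structure not isomorphic to $(\omega',J')$. This use of uniqueness is as in \cite{LWZ}.

Take the $\eta$ which corresponds to $s/2$ and $C^k$, and put $\cN=\cU_s\cap\{Ca<\eta\}$. This set is nonempty by adjacency. Since $Ca$ decreases, induction shows that a flow starting in $\cN$ is global and lies in $\cU_{s/2}$ for $t\ge1$. Along it,
\[
\frac d{dt}Ca=-2\int|\cD S|^2d\mu\le-2c\,Ca^b .
\]
So $Ca\to0$ uniformly, and the flow converges to $(M,\omega',J')$ in the smooth Cheeger--Gromov topology. After a uniform time we have $Ca<\eta/2$.

Let $\cN'$ consist of $\cN$ and all smooth potentials within $r$ in $C^{4,1/2}$ of these late time slices. For small $r$, $(*)$ and parabolic smoothing show that flows starting in $\cN'$ lie in $\cN$ at time $1$. Hence $\cN'$ is trapping, and Theorem \ref{attract} finishes the proof.
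\end{proof}

\section{Further discussion}

\subsection{Examples with moderate growth: toric manifolds}

Let $(M^n,\omega,J)$ be toric, with closed moment polytope $P=\{x\mid\ell_a(x)\ge0\text{ for all }a\}$. We do not assume that $\omega$ is extremal. The Legendre transform sends an invariant potential $\vp$ to a convex function $v$ on $P$, its symplectic potential. It reverses order and preserves $L^\infty$ distances. It identifies the invariant part of $(\cE^p,d_p)$ isometrically with the convex functions in $L^p(P,dx/|P|)$; see \cite{DG}.

Let $\cS$ be the image of the invariant part of $\cH$. For $v\in\cS$, the function $v-\sum\ell_a\log\ell_a$ and the inverse Hessian $(v^{ij})$ are smooth on $P$. The K-energy is convex on $\cS$, with gradient $S-\uS$. By Abreu \cite{Ab} and Donaldson \cite{Don02},
\begin{equation}\label{ibp}
\int_PS\,k\,dx=\int_{\partial P}k\,d\sigma-\int_Pv^{ij}k_{ij}\,dx,\qquad k\in C^2(P),
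\end{equation}
where $d\sigma$ is a positive multiple of Lebesgue measure on each facet. In particular $\uS>0$.

For a vertex $o$ of $P$, define
\[
h_o(x)=v(x)+\nabla v(x)\cdot(o-x),\qquad G_o(v)=\int_Pe^{\alpha h_o}dx .
\]
Here $\alpha$ is fixed so that $\alpha\ell_a(o)\ge6$ whenever $\ell_a(o)\ne0$. The functional $G_o$ is convex in $v$. Since $v$ is convex and $x$ is a convex combination of the vertices,
\begin{equation}\label{hv}
h_o(x)\le v(o),\qquad v(x)\le\max_oh_o(x).
\end{equation}

\begin{lemma}\label{toricG}
For $v\in\cS$, the derivative of $G_o$ at $v$ in the direction $\uS-S$ is at most $C_2G_o(v)$, where $C_2=n(n+2)\alpha^2+\alpha\uS$.
\end{lemma}

\begin{proof}
Translate so that $o=0$. Put $Z=x\cdot\nabla$, $h=v-Zv$ and $U=e^{\alpha h}$. Then $U$ is a smooth positive multiple of $\prod\ell_a^{\alpha\ell_a(0)}$. The field $Z$ is tangent to the facets through $0$, and $U$ vanishes to order at least $6$ on the other facets. So the identity $\int_P(Z+n)F\,dx=0$ holds for each function $F$ to which we apply it below.

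The derivative of $G_o$ in a direction $\eta$ is $\alpha\int U(\eta-Z\eta)=\int k\eta$, where $k=\alpha(Z+n+1)U$. We have $\int_Pk=\alpha G_o$. On a facet through $0$, the integral of $(Z+n-1)U$ vanishes. Hence $\int_{\partial P}k\,d\sigma=2\alpha\int_{\partial P}U\,d\sigma\ge0$. By \eqref{ibp}, it suffices to show
\begin{equation}\label{goal}
\int_Pv^{ij}k_{ij}\le n(n+2)\alpha^2G_o .
\end{equation}

Let $g=(v_{ij})$, and define the symmetric matrices
\[
A=g^{-1/2}(g+Zg)g^{-1/2},\qquad B=\alpha\,g^{1/2}xx^Tg^{1/2}.
\]
From $\nabla h=-gx$ and $\nabla^2h=-(g+Zg)$ we get
\[
g^{-1/2}(\nabla^2U)g^{-1/2}=\alpha U(B-A),\qquad ZU=-U\tr B,\qquad Z\tr B=\tr B+\tr AB .
\]
Also $(\tr B)^2=|B|^2$. Taking $F=U$ and $F=U\tr B$ gives
\begin{equation}\label{two}
\int U\tr B=nG_o,\qquad\int U\big((n+1)\tr B+\tr AB-|B|^2\big)=0 .
\end{equation}
Next, $k_{ij}=\alpha(Z+n+3)U_{ij}$. Taking $F=v^{ij}U_{ij}$ gives
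\[
\int v^{ij}k_{ij}=\alpha\int(3v^{ij}-Zv^{ij})U_{ij}=\alpha^2\int U\tr\big((2\,\mathrm{Id}+A)(B-A)\big).
\]
Adding $\alpha^2$ times the second identity of \eqref{two} completes a square:
\[
\int v^{ij}k_{ij}=\alpha^2\int U\big(2\tr(B-A)-|B-A|^2+(n+1)\tr B\big).
\]
Since $2\tr(B-A)-|B-A|^2\le n$, the first identity of \eqref{two} gives \eqref{goal}.
\end{proof}

For global smooth flows, this lemma and \eqref{hv} already give moderate growth. To pass through singularities we apply the lemma to the minimizing steps. Li and Wang \cite{LW} proved that on any compact K\"ahler manifold these steps are $C^{4,\beta}$ when the center is smooth; see also Hisamoto \cite{His}. We need smoothness in order to iterate, and we give a direct proof in the toric case. It uses the following theorem of Chen and Cheng \cite{CC}: bounds on the entropy, on $|S(\vp)|$ and on $|\sup\vp|$ imply $C^{-1}\omega\le\omega_\vp\le C\omega$ and $\|\vp\|_{C^{3,1/2}}\le C$.

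\begin{lemma}\label{resolvent}
If $v_0\in\cS$ and $\lambda>0$, then $v=W_\lambda v_0$ belongs to $\cS$, and $v+\lambda(S(v)-\uS)=v_0$.
\end{lemma}

\begin{proof}
We solve, for $s\in[0,1]$,
\begin{equation}\label{path}
v+\lambda(S(v)-\uS)=F_s,\qquad F_s=v_0+(1-s)\lambda(S(v_0)-\uS).
\end{equation}
For $s=0$, the function $v_0$ is a solution.

\emph{Openness.} We regard \eqref{path} as an equation for the invariant K\"ahler potential $\vp$. Let $x_\vp$ be its moment map. The definition of the Legendre transform gives
\[
(v-F_s)\circ x_\vp=-\vp-\sum_a\ell_a(x_\vp)\log\frac{\ell_a(x_\vp)}{\ell_a(x_0)}+\Theta(s,x_\vp,x_0),
\]
with $\Theta$ smooth. In a toric chart where $\{\ell_a=0\}$ corresponds to $\{z_1=0\}$, we have
\[
\ell_a(x_\vp)=|z_1|^2\int_0^12\tau\,(g_\vp)_{1\bar1}(\tau z_1,z')\,d\tau .
\]
So $\vp\mapsto(v-F_s)\circ x_\vp$ is a smooth map from $C^{l,1/2}$ to $C^{l-2,1/2}$ for $l\ge3$, bounded on bounded sets of uniformly positive potentials. At a solution, the first order terms in the linearization of \eqref{path} cancel, and what remains is $-(1+\lambda\cD^*\cD)$. This operator is invertible on invariant functions. Solutions are smooth by elliptic regularity.

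\emph{Closedness.} By convexity, a solution minimizes $\cK+\|\cdot-F_s\|_{L^2}^2/2\lambda$ on $\cS$, and $\cK$ lies above its tangent plane at $v_0$. Hence $\|v\|_{L^2}\le C$ and $\cK(v)\le C$. By \eqref{CT} with $\psi=0$, the entropy is bounded. A convex function with bounded $L^2$ norm is bounded from below, so \eqref{path} gives $S\le C$.

These bounds control $\|\vp\|_{L^\infty}$, by a variant of the maximum principle of \cite{CC} (see also \cite{LW}). Lemma \ref{MT} with $q=1$ gives $w_1\in\cH$ with $\sup w_1=0$ and $\vp_-\le C(1-w_1)^{n/(n+1)}$. With $f=\omega_\vp^n/\omega^n$, solve
\[
\mu_{w_2}=b^{-1}\sqrt{1+(\log f)^2}\;\mu_\vp,\qquad\sup w_2=0 .
\]
The constant $b$ is bounded by the entropy. Let $\delta=\alpha_0/4$, and choose $N>0$ with $\Ric(\omega)\ge(2\delta-N)\omega$. The function $\Psi=\log f+\delta(w_1+w_2)-N\vp$ satisfies
\[
\Delta_\vp\Psi\ge-S-Nn+\delta n\,(b^{-1}|\log f|)^{1/n}.
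\]
Thus $\log f\le C$ at a maximum point of $\Psi$. Since $\delta w_1-N\vp\le C$, we get $\Psi\le C$. By \eqref{sup}, $f\le Ce^{-\delta(w_1+w_2)}$, which is bounded in $L^2$ by \eqref{skoda}. Ko\l odziej's estimate \cite{Kol} now bounds $\|\vp\|_{L^\infty}$. Then $v$ is bounded, and so is $S$ by \eqref{path}. The theorem of Chen and Cheng and elliptic bootstrapping give bounds of all orders. Hence \eqref{path} has a solution $v\in\cS$ at $s=1$.

\emph{Identification.} Apply \eqref{EVI} to the smooth flow starting from $v$ and differentiate at $t=0$. This gives $\cK(v')\ge\cK(v)+\langle S(v)-\uS,v'-v\rangle_{L^2}$ for all convex $v'\in L^2$. So $v$ minimizes $\cK+d(\cdot,v_0)^2/2\lambda$ among invariant potentials. The minimizer in $\cE^2$ is unique and hence invariant, so it equals $v$.
\end{proof}

\begin{proposition}\label{growth}
Suppose $\vp_0\in\cE^p$ is torus invariant and $p>2$. Then for each $q\in[1,p)$, the weak Calabi flow starting from $\vp_0$ stays in $\cE^q$ and satisfies $d_q(0,\vp(t))\le C(1+t)$.
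\end{proposition}

\begin{proof}
First let $v_0\in\cS$ and $v_j=W_\lambda^jv_0$. By the convexity of $G_o$ and Lemmas \ref{toricG} and \ref{resolvent},
\[
G_o(v_j)\le G_o(v_{j-1})+C_2\lambda\,G_o(v_j).
\]
Take $\lambda=t/j$ and let $j\to\infty$. By \eqref{hv} and Fatou's lemma,
\begin{equation}\label{expbound}
\int_Pe^{\alpha v(t)}dx\le C\exp\Big(\alpha\sup_Pv_0+C_2t\Big).
\end{equation}
This extends to bounded invariant potentials, which are decreasing limits of smooth invariant ones.

For general $\vp_0$ and $N\ge1$, let $v^N(t)$ be the flow starting from $\max(\vp_0,-N)$. On the open set $\{\vp_0<-N\}$ this potential has measure $\mu_0$. By contraction and \eqref{darvas},
\[
\|v(t)-v^N(t)\|_{L^2}^2\le C\int_{\{\vp_0<-N\}}\vp_0^2\,(d\mu_{\vp_0}+d\mu_0)\le CN^{2-p}.
\]
Since $v^N(0)\le N+C$, Chebyshev's inequality and \eqref{expbound} give
\[
|\{v(t)>3N\}|\le|\{v^N(t)>2N\}|+CN^{-p}\le Ce^{-\alpha N+C_2t}+CN^{-p}.
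\]
Hence $\|v(t)_+\|_{L^q}\le C(1+t)$. By convexity, $v(t)\ge-C\|v(t)\|_{L^2}\ge-C(1+t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Apply Proposition \ref{growth} with $n<q<p$, and then Theorem \ref{T2}.
\end{proof}

\subsection{Singularities which persist for all time}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $k\in C^2(P)$ be convex and nonnegative. By \eqref{ibp}, $\int(S-\uS)k\le\int_{\partial P}k\,d\sigma$ on $\cS$. Sum this over the steps of Lemma \ref{resolvent} and pass to the limit. We obtain
\begin{equation}\label{lower}
\int_Pv(t)\,k\,dx\ge\int_Pv(0)\,k\,dx-t\int_{\partial P}k\,d\sigma .
\end{equation}
By approximation, this holds for every invariant weak flow.

Choose coordinates in which $0$ is a vertex and $P$ agrees with the positive orthant near $0$. Put $\ell=x_1+\dots+x_n$, fix $c_0>\max_P\ell$, and let
\[
v(0)=\ell^{-1}\log(c_0/\ell).
\]
This function is convex and lies in $L^p$ for all $p<n$. Since $n\ge3$, it defines a point of $\cE^2$, and Proposition \ref{growth} gives the required growth.

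For small $r$, take $k=(1-\ell/r)_+^3$. Both $\int_{\partial P}k\,d\sigma$ and $\|k\|_{L^{n/(n-1)}}$ are constant multiples of $r^{n-1}$, while $\int v(0)k\ge cr^{n-1}\log\frac1r$. By \eqref{lower} and H\"older's inequality,
\[
\|v(t)\|_{L^n}\ge c\log\frac1r-Ct .
\]
Letting $r\to0$ shows that $\vp(t)\notin\cE^n$.
\end{proof}

\subsection{Further study}

1. By Theorem \ref{T2}, Donaldson's conjecture for extremal classes in dimension $n\ge3$ is equivalent to the estimate $d_p(0,\vp(t))=O(t)$, for some $p>n$, along global smooth solutions. We have proved this estimate only for torus invariant flows. Theorem \ref{T4} shows that a general proof must use more about the initial potential than its membership in $\cE^2$.

2. On an extremal surface, Theorem \ref{T1} confines the singularities of each flow to a bounded time interval. It does not decide whether a flow with smooth initial data can develop one.

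\end{document}
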